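\documentclass{article}
\usepackage[a4paper,total={6in,8.5in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,makecell,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{procedure}[theorem]{Procedure}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tO}{\tilde O}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Var}{Var}

\title{Sliding Windows Are Not Much Harder than Deletions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give general reductions from the sliding window model to the turnstile model. They apply to any problem that tolerates a $(1\pm\eta)$ change in each frequency. Every linear sketch of $S$ bits yields a sliding window algorithm using $O(S^2\eta^{-2}\log^6 m)$ bits on streams of length $m$, and the exponent of $S$ in this bound is optimal. If the problem ignores the signs of the frequencies and tolerates an inverse-polynomial additive change, then every $S$-bit turnstile algorithm, linear or not, yields a sliding window algorithm using only $\tO(S/\eta^6)$ bits. In particular, every polynomially bounded absolute norm can be approximated on sliding windows as accurately as in turnstile streams, up to a factor $1+\eps$, and in the same space up to a factor $\poly(\eps^{-1}\log n)$. These results answer the turnstile-to-window direction of a question asked by Sohler in 2006. The main tool is a procedure that turns a sample of $\tO(d)$ coordinates into a $d$-dimensional sketch of a slightly perturbed input, with negligible error in total variation.
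\end{abstract}

\section{Introduction}

A system that summarizes a data stream has two reasons to forget an item. The item may be deleted, and then the system is told what to remove. Or the item may become too old, and then the system is told nothing. The first situation is the \emph{turnstile model}, and the second is the \emph{sliding window model} \cite{DGIM}.

Deletions have an essentially universal solution, which is to maintain a linear sketch \cite{LNW,JLY}. Expiration has instead been handled one problem, or one family of functions, at a time. For frequency moments and heavy hitters, a long line of work \cite{BO,BGLWZ,WZ} led to the nearly tight bounds of Feng, Swartworth and Woodruff \cite{FSW}. They show, for instance, that estimating $F_p$ on a window for $1<p\le2$ takes $\eps^{-p}\log^2n+\eps^{-2}\log n$ bits, up to lower-order factors. This is only about one logarithmic factor more than the size of a linear sketch.

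It is natural to ask whether this reflects special properties of $F_p$ or a relation between the two models. Sohler asked in 2006 whether, under suitable assumptions, the models are equivalent for approximation algorithms \cite{Soh}. Some approximation is necessary, since counting ones exactly takes a single counter in the turnstile model and linear space on a window \cite{DGIM}.

We show that it is enough to allow a small perturbation of the frequencies. We need no smoothness, monotonicity, subadditivity or symmetry, and the answer need not be a number.

\subsection{Our models}

\paragraph{The sliding window model.}
A stream $u_1,\dots,u_m\in[U]$ is fixed in advance. For an interval of times $W$, let $x^W$ be the frequency vector of the items in $W$. At time $t$ the algorithm may be given any $\tau\le t$, and must answer a question about $x^W$ for $W=[\tau,t]$. Our lower bound holds even when the window length is fixed. We let $\eta\in(0,1/4]$ be an accuracy parameter and $n$ a sufficiently large upper bound on $m$, $U$ and $1/\eta$.

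Space is the number of bits kept between updates. As in other reductions between streaming models, computation is unrestricted and the random string is free. Newman's argument \cite{New} replaces this string by $O(\log m+\log\log U)$ stored bits, adding $1/\poly(m)$ to the failure probability.

\paragraph{Problems.}
A problem $\cP$ assigns a set $\cP(x)$ of correct answers to each $x\in\R^U_{\ge0}$. An answer is \emph{$(\eta,\zeta)$-correct} for $x$ if it belongs to $\cP(y)$ for some $y\ge0$ with
\[
|y_i-x_i|\le\eta x_i+\zeta\qquad\text{for all } i .
\]
If $\cP$ depends only on the support of $x$, then an $(\eta,0)$-correct answer is correct. If $\cP$ asks to approximate a monotone function that is homogeneous of degree $p$, the loss is a factor $(1\pm\eta)^p$. Examples are clustering costs, maximum cut values and weighted subgraph counts.

\paragraph{Turnstile algorithms and linear sketches.}
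A turnstile algorithm reads updates $\pm e_i$ with sum $z\in\Z^U$. It \emph{solves $\cP$ at scale $M$} if it returns an element of $\cP(z/M)$ whenever $z\ge0$. It solves $\cP$ \emph{with signs} if it returns an element of $\cP(|z|/M)$ for every $z$, as the usual algorithms for norms, moments and heavy hitters do. For homogeneous problems the scale is immaterial.

A \emph{linear sketch of size $S$} is a turnstile algorithm that stores only $\phi(z)$, where $\phi$ is a random homomorphism from $\Z^U$ to an abelian group of order at most $2^S$. This includes bounded integer counters and counters over finite fields.

\subsection{Prior Work}

Exponential histograms \cite{DGIM} and smooth histograms \cite{BO} apply to functions for which a prefix that is negligible now stays negligible later. Difference estimators \cite{WZ} and strong estimators \cite{FSW} sharpen this approach for moments. Other frameworks cover sums $\sum_i g(x_i)$ \cite{BOR}, problems with online coresets \cite{BDM}, and problems with bucketing-based sketches \cite{EMMZ}. None of them applies to an arbitrary sketch.

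Even simple norms, such as the top-$k$ norm, fail to be smooth. Krauthgamer and Reitblat \cite{KR} turn an insertion-only $C$-approximation of a monotone subadditive function into a $(2+\eps)C^2$-approximation on windows. Braverman, Wei and Zhou \cite{BWZ} obtain a $(1+\eps)$-approximation for symmetric norms by adapting a particular algorithm.

Turnstile algorithms were related to linear sketches in \cite{LNW,HLY}, and for streams of polynomial length by Jiang, Liu and Yu \cite{JLY}. Integer sketches were related to real sketches in \cite{GLWYZ}. We need a variant of these results (Lemma~\ref{lem:lift}), for which we include a proof.

\subsection{Our Results}

\begin{table}[htbp]
\centering\small
\begin{tabular}{|c|c|c|}
\hline
\textbf{Given in $S$ bits} & \textbf{Previous result on windows} & \textbf{New result}\\
\hline
\makecell{Turnstile $C$-approximation\\ of an absolute norm} &
\makecell{ratio $(2+\eps)C^2$ \cite{KR};\\ ratio $1+\eps$ if symmetric \cite{BWZ}} &
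\makecell{ratio $(1+\eps)C$,\\ $\tO(S/\eps^6)$ bits}\\
\hline
\makecell{Turnstile algorithm for\\ any problem, with signs} & no general reduction & $\tO(S/\eta^6)$ bits\\
\hline
Linear sketch for any problem & no general reduction &
\makecell{$O(S^2\eta^{-2}\log^6m)$ bits;\\ sometimes $\Omega(S^2/\log^2S)$}\\
\hline
\end{tabular}
\caption{Sliding window algorithms obtained from turnstile algorithms.}
\end{table}

\paragraph{Nearly linear space.} Our main result preserves the space of the turnstile algorithm up to a factor $\poly(\eta^{-1}\log n)$.

\begin{theorem}\label{thm:main}
Suppose that a turnstile algorithm using $S$ bits solves $\cP$ with signs at scale $n^{10}$, with failure probability $\delta$ on every stream of length at most $n^{30}$. Then there is a sliding window algorithm using $\tO(S/\eta^6)$ bits whose answer on any fixed window is $(\eta,1/n)$-correct with probability $1-\delta-O(1/n)$.
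\end{theorem}

A norm is \emph{absolute} if $\|x\|$ depends only on $|x_1|,\dots,|x_U|$. This class contains all symmetric norms, their weighted versions, and their cascades.

\begin{cor}\label{cor:norm}
Let $\|\cdot\|$ be an absolute norm with $1\le\|e_i\|\le n$ for all $i$, and let $1/n\le\eps\le1$. Suppose that it can be $C$-approximated with probability $2/3$ in $S$ bits on turnstile streams of a sufficiently large polynomial length. Then $\tO(S/\eps^6)$ bits suffice to $(1+\eps)C$-approximate it on all windows at all times, with high probability.
\end{cor}

\paragraph{Arbitrary problems.} At quadratic cost we can drop the assumption on signs. For linear sketches we also drop the additive error and all dependence on $U$.

\begin{theorem}\label{thm:general}
Let $M=\lceil(\lfloor\log_2m\rfloor+1)/\eta\rceil$. Suppose that a linear sketch of size $S\ge\log_2 m$ solves $\cP$ at scale $M$, with failure probability $\delta$ on every $z\ge0$ with $\|z\|_1\le2Mm$. Then there is a sliding window algorithm using
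\[
O(S^2\eta^{-2}\delta^{-2}\log^6m)
\]
bits whose answer on any fixed window is $(\eta,0)$-correct with probability $1-2\delta$.
\end{theorem}

\begin{cor}\label{cor:general}
For constant $\delta$, Theorem~\ref{thm:main} holds without the words ``with signs'', with space $\tO(S^2/\eta^2)$ and failure probability $2\delta+O(1/n)$.
\end{cor}

\paragraph{Lower bounds.} The exponent of $S$ in Theorem~\ref{thm:general} cannot be improved.

\begin{theorem}\label{thm:lower}
For every large $h$ there is a decision problem, depending only on the support, with the following properties. It has a linear sketch of size $O(h\log h)$ that fails with probability at most $h^{-3}$ on every $z\ge0$ with $\|z\|_1\le h^3$. Solving it with probability $2/3$ on windows of length $h+1$, in streams of length at most $2h$, requires $\Omega(h^2)$ bits.
\end{theorem}

This problem has an exponentially large universe. We leave open whether $S\cdot\poly(\eta^{-1}\log n)$ bits suffice without the assumption on signs. We have not optimized the powers of $\eta$ and $\log n$, and for $F_p$ itself the bounds of \cite{FSW} are sharper. We make no claim about running time.

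\subsection{Notation}

We put $L=\lfloor\log_2n\rfloor+1$, and $\tO$ hides powers of $L$. A quantity is \emph{negligible} if it can be made at most $n^{-c}$, for any desired constant $c$, by adjusting other constants. An event holds \emph{with high probability} (w.h.p.) if its complement has negligible probability. From now on $C$ denotes a sufficiently large constant. We write $\TV$ for total variation distance and $\preceq$ for the positive semidefinite order. An algorithm that would exceed its space bound stops and is counted as failing.

\subsection{Technical Overview}

We cannot compute the sketch of $x^W$. However, it is enough to \emph{sample} the sketch of a random vector $y$ close to $x^W$, provided that the law of $y$ does not depend on the sketching matrix. The original decoder then succeeds. We know nothing else about this decoder, so the sample must be accurate in total variation.

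\paragraph{Arbitrary sketches.}
We slightly perturb the weight of each dyadic interval of time. This adds a random group element to the sketch. An old block of the stream can be summarized coarsely once the noise from newer blocks hides it. Adding independent noise never increases total variation distance, so a hidden block stays hidden. This replaces the smoothness assumption of \cite{BO}. Each block that is not hidden increases the entropy of the noise, which is at most $S$. Hence about $S$ blocks, of $S$ bits each, suffice.

\paragraph{From a sample to a sketch.}
For Theorem~\ref{thm:main} the sketch is a real matrix with columns $a_i\in\R^d$. Our goal is to generate $\sum_i(\sigma_i+\alpha g_i)x_ia_i$, for random signs $\sigma_i$ and Gaussians $g_i$, from a leverage score sample of $\tO(d)$ terms. Reweighting the sample gives the right covariance on average. But it gives the wrong higher moments, and these errors add up over the $d$ directions.

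We correct all moments at once by allowing \emph{negative variance}. A sampled term usually adds Gaussian variance along $a_i$. Occasionally it instead removes a larger amount of variance and adds a non-Gaussian correction. The net variance is positive on average, so by matrix concentration the other terms pay for each removal. The procedure is in the spirit of a Bernoulli factory \cite{KO}. Related results compare sparse sketches in total variation with Gaussian sketches, using at least quadratically many rows \cite{KPW}, or with sub-Gaussian designs \cite{Der}. We need a prescribed distribution from nearly linearly many terms.

\paragraph{Sampling from a window.}
Leverage score sampling on windows is known when every update is a new row \cite{BDM}. Here the row $x_ia_i$ is spread over many updates, and $x_i$ can only be estimated. The estimation errors depend on the sketching matrix, which we cannot allow. We remove this dependence by Poisson thinning. Unbiased estimates of $x_i$ let us run a Poisson process of rate exactly $x_i$, and its arrival times give an estimate whose law depends on $x_i$ alone.

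\paragraph{Lower bounds.}
A sketch can test whether a query is orthogonal to a set of vectors by storing one random linear combination of them. A window algorithm must do this for a whole chain of subspaces, which encodes a matrix of bits.

\section{Preliminary Results}

A \emph{dyadic interval of level $h$}, for $0\le h<L$, has the form $((j-1)2^h,j2^h]$. The maximal dyadic subintervals of $W$ partition $W$, and we call them its \emph{parts}. Among the level-$h$ intervals inside $W$, only the first and the last can be parts, because each of the others has its sibling in $W$. So $W$ has at most $2L$ parts.

The next lemma replaces a turnstile algorithm by real linear measurements. Its proof feeds the algorithm random updates and conditions on the sequence of states, as in \cite{HLY,JLY}. Proofs omitted from the main text are in the appendix.

\begin{lem}\label{lem:lift}
Suppose that an $S$-bit turnstile algorithm, on every stream of length at most $n^{30}$ with sum $z$, returns an element of a set $\cP'(z)$ with probability at least $1-\delta$. Then there are a random matrix $A\in\R^{d\times U}$ with orthonormal rows, where $d=O(S+\log n)$, and an accompanying randomized decoder, such that:
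\begin{enumerate}
\item For each $y\in\R^U$ with $\|y\|_2\le3n$, with probability $1-\delta-O(1/n)$, the decoder maps $Ay$ to an element of $\cP'(z)$ for some $z$ with $\|z/n^{10}-y\|_\infty\le1/(4n)$.
\item Moving the decoder's input by $\Delta$ changes its output law by at most $n^2\|\Delta\|_2$ in total variation.
\end{enumerate}
\end{lem}

\section{Warmup: Quadratic space for every sketch}

In this section $L=\lfloor\log_2m\rfloor+1$, and $U$ is arbitrary.

\subsection{Constructing a histogram over a group}

Let $G$ be an abelian group with $|G|\le2^S$, and let $\beta\in(0,1)$. At most $m$ elements $b_1,b_2,\dots$ of $G$ arrive one at a time. Give each index an independent uniform color in $\{1,2,3\}$, and set $g_j=1,-1,0$ when $j$ has color $1,2,3$ respectively.

We partition the indices seen so far into consecutive \emph{buckets}. A bucket $B$ stores its endpoints and the sums $V_1,V_2,V_3$ of its elements of each color. Thus $\sum_{j\in B}g_jb_j=V_1-V_2$.

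\begin{defn}[Hidden bucket]
The \emph{differences} of a bucket are the six elements $V_c-V_{c'}$ with $c\ne c'$. Let $N_B$ be the sum of one uniformly random difference from each bucket newer than $B$, chosen independently. The bucket $B$ is \emph{hidden} if $\TV(N_B,N_B+v)\le\beta$ for each of its differences $v$.
\end{defn}

Whether a bucket is hidden depends only on the multisets $\{V_1,V_2,V_3\}$ of the stored buckets.

\begin{procedure}[Group histogram]\label{proc:hist}
\leavevmode

\emph{Update.} Put the new index in its own bucket. While there are adjacent hidden buckets $B$ (older) and $B'$ (newer) with $|B'|\ge|B|/2$, merge the oldest such pair.

\emph{Query $(a,\mu)$.} Let $Y$ be the sum of $V_1-V_2$ over all buckets newer than the one containing $a$. If $a$ is alone in its bucket, return $(\mu+g_a)b_a+Y$. Otherwise return $Y$.
\end{procedure}

\begin{lem}[Number of buckets]\label{lem:buckets}
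After every update there are $O(LS/\beta^2)$ buckets.
\end{lem}

\begin{lem}[Accuracy of the histogram]\label{lem:hist}
Fix $b_1,\dots,b_k$, an index $a\le k$ and an integer $0\le\mu\le M$. Over the random colors, the answer to the query $(a,\mu)$ is within total variation distance $(M+1+2L)\beta$ of $\mu b_a+\sum_{j=a}^kg_jb_j$.
\end{lem}

\subsection{The reduction}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Draw the sketch $\phi$ and set $\beta=\delta/(4LM)$. For each level, run an independent copy of Procedure~\ref{proc:hist} on the elements $\phi(x^I)$, as the dyadic intervals $I$ of that level are completed. For each level also keep the sketches of the last completed interval and of the unfinished one. By Lemma~\ref{lem:buckets}, the space is $O(L^2S^2/\beta^2)$, as claimed.

Fix a window $W$. Let $g_I\in\{0,\pm1\}$ be given by the color of $I$, and put
\[
z=Mx^W+\sum_{I\subseteq W\text{ dyadic}}g_Ix^I .
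\]
Each time lies in at most $L$ dyadic intervals. So $|z_i/M-x_i^W|\le\eta x_i^W$ for all $i$, and $\|z\|_1\le 2Mm$. Since $z$ is independent of $\phi$, decoding $\phi(z)$ gives an $(\eta,0)$-correct answer with probability at least $1-\delta$.

Write $x^W$ as the sum over the parts of $W$, and split $\phi(z)$ by levels. Suppose that the intervals of one level inside $W$ have sketches $b_a,\dots,b_k$. This level contributes $\mu b_a+\sum_{j=a}^kg_jb_j$, where $\mu=M$ if the first interval is a part and $\mu=0$ otherwise. It also contributes the stored element $Mb_k$ if $k>a$ and the last interval is a part.

The levels are independent given $\phi$. By Lemma~\ref{lem:hist}, we can therefore produce an element whose law is within $L(M+1+2L)\beta\le\delta$ of the law of $\phi(z)$. We decode this element.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:general}]
Apply Lemma~\ref{lem:lift} with $\cP'(z)=\cP(z/n^{10})$ for $z\ge0$, allowing every answer for other $z$. Let $A'$ be $n^6A$ rounded to integers. For $z\ge0$ with $\|z\|_1\le2Mm$, the entries of $A'z$ can be stored modulo $\poly(n)$ without loss. This is a linear sketch of size $\tO(S)$.

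The sketch determines $Ay$ to within $O(n^{-4})$, where $y=z/M+\frac1{4n}\mathbf 1$. Every vector within $1/(4n)$ of $y$ in each coordinate is nonnegative. By the two parts of Lemma~\ref{lem:lift}, the decoder's answer is $(0,1/(2n))$-correct for $z/M$ with probability $1-\delta-O(1/n)$. Now apply Theorem~\ref{thm:general} to the problem of returning such an answer.
\end{proof}

\section{Improving the dependence on $S$}

In this section we prove the following theorem, which does not refer to any problem or decoder.

\begin{theorem}[Simulating a real sketch]\label{thm:sim}
Let $A\in\R^{d\times U}$ have orthonormal rows. There is a sliding window algorithm using $\tO(d/\eta^6)$ bits with the following property. For every stream and window $W$ there is a random $y\in\R^U$, whose law does not depend on $A$, such that:
\begin{enumerate}
\item w.h.p., $\big||y_i|-x_i^W\big|\le\eta x_i^W+1/(2n)$ for all $i$;
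\item the output is within negligible total variation distance of $Ay$.
\end{enumerate}
\end{theorem}

\subsection{Preliminary Results}

We may assume $1\le d\le U$. Let $a_1,\dots,a_U$ be the columns of $A$, so that $\|a_i\|_2\le1$. Put $\lambda=n^{-5}$ and
\[
\ell_i(Q)=a_i^\top Q^{-1}a_i,\qquad
\Sigma(x)=\sum_ix_i^2a_ia_i^\top,\qquad
H_W=\sum_{I\subseteq W\text{ dyadic}}\big(\Sigma(x^I)+\lambda\Id\big).
\]
The matrix $H_W$ increases with $W$. For nonempty $W$,
\begin{equation}\label{eq:H}
\frac{\Sigma(x^W)+\lambda\Id}{2L}\preceq H_W\preceq L\,\Sigma(x^W)+2n\lambda\Id .
\end{equation}
The first inequality is Cauchy--Schwarz over the parts of $W$. The second holds because intervals of one level are disjoint and there are at most $2n$ dyadic intervals. A \emph{guide for $W$} is a matrix $Q_W$ with $H_W/4\preceq Q_W\preceq H_W$.

We use the matrix Bernstein inequality, its standard consequence for row sampling, and the bound on online leverage scores from \cite{CMP}.

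\begin{lem}[\cite{Tro}]\label{lem:bern}
Let $X_j$ be independent symmetric $d\times d$ matrices with $\E X_j=0$, $\|X_j\|\le b$ and $\|\sum_j\E X_j^2\|\le v$. Then
\[
\Pr\Big[\Big\|\sum_jX_j\Big\|\ge\eps\Big]\le2d\exp\Big(-\frac{\eps^2}{2v+2b\eps/3}\Big).
\]
In particular, suppose $\sum_jb_jb_j^\top\preceq H$ and $\eps\le1$. Keep each term independently with probability $p_j\ge\min(1,CL\eps^{-2}b_j^\top H^{-1}b_j)$ and give it weight $1/p_j$. Then w.h.p.\ the change in the sum lies between $-\eps H$ and $\eps H$.
\end{lem}

\begin{lem}\label{lem:pot}
Let $B_1,B_2,\dots\succeq0$, and suppose that $\Phi_j=\lambda\Id+B_1+\dots+B_j\preceq\poly(n)\Id$ for all $j$. Then $\sum_j\tr(B_j\Phi_j^{-1})=O(dL)$.
\end{lem}

\begin{proof}
Each eigenvalue $\mu$ of $B_j\Phi_j^{-1}$ satisfies $\mu\le-\ln(1-\mu)$. Hence the $j$th trace is at most $\ln\det\Phi_j-\ln\det\Phi_{j-1}$, and the sum telescopes.
\end{proof}

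\subsection{Algorithm Overview}

Each coordinate $i$ receives a uniform threshold $R_i\in[0,1]$. When a dyadic interval ends, we recover perturbed frequencies for the coordinates whose leverage in that interval is large compared with $R_i$. We discard these records as later items reduce their leverage. An independent data structure supplies the guides with which leverage is measured. At query time we assemble a leverage score sample of the window from its parts, and convert the sample into a sketch.

\subsection{Sampling Techniques}

\paragraph{From a sample to a sketch.}
Fix $\alpha\in(0,1]$. Let $\xi=\sigma+\alpha g$, where $\sigma$ is a uniform sign and $g$ is an independent standard Gaussian. Let $\theta=1/(C_1L^2)$ for a large constant $C_1$, and take $C$ large compared with $C_1$.

\begin{lem}[One-dimensional identity]\label{lem:oned}
Let $p\in(0,1)$ and $h^2=\theta p/(1+\alpha^2)$. There is a probability distribution $\rho_p$ on $\R$ such that the mixture
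\[
(1-p)\,\cN(0,1)+p\Big(1-\frac\theta4\Big)\cN(0,1+\theta)+\frac{p\theta}4\,\rho_p
\]
is within negligible total variation distance of the law of $h\xi$ plus an independent standard Gaussian.
\end{lem}

\begin{procedure}[Sketch from a sample]\label{proc:factory}
The input is a matrix $\Gamma_0\succ0$, together with a vector $b_i\in\R^d$ and a probability $p_i$ for each sampled index $i$. Independently for each sampled $i$, choose a pair $(s_i,c_i)$.
\begin{enumerate}
\item If $p_i=1$, take $(\sigma_i,\alpha^2)$ for a uniform sign $\sigma_i$.
\item If $p_i<1$, let $v_i=(1+\alpha^2)/(\theta p_i)$. With probability $1-\theta/4$ take $(0,\theta v_i)$. Otherwise take $(\sqrt{v_i}\,Y_i,-v_i)$, where $Y_i\sim\rho_{p_i}$.
\end{enumerate}
Let $D=\alpha^2\Gamma_0+\sum_ic_ib_ib_i^\top$. If $D\succeq0$, return a draw from $\cN(\sum_is_ib_i,D)$. Otherwise return $0$.
\end{procedure}

\begin{lem}[Sampling simulates sketching]\label{lem:factory}
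Let $\Gamma=\Gamma_0+\sum_{i\in[U]}b_ib_i^\top$. Sample each index independently with probability
\[
p_i\ge\min\big(1,\;C\alpha^{-2}L^3\,b_i^\top\Gamma^{-1}b_i\big).
\]
Over the sample and its own coins, the output of Procedure~\ref{proc:factory} is within negligible total variation distance of $\sum_{i\in[U]}\xi_ib_i+\cN(0,\alpha^2\Gamma_0)$. Here the $\xi_i$ are copies of $\xi$, and all summands are independent.
\end{lem}

\paragraph{Frequencies with a prescribed error distribution.}

\begin{defn}[Jitter]
Let $k=\lceil CL/\eta^2\rceil$. The \emph{$\eta$-jitter} of $x>0$ is $k/Y$ rounded down to a power of $1+\eta/2$, where $Y$ is the $k$th arrival time of a Poisson process of rate $x$. The jitter of $0$ is $0$. To jitter a vector, we jitter its coordinates independently.
\end{defn}

Since $xY$ is a sum of $k$ independent standard exponentials, the jitter lies in $(1\pm\eta)x$ w.h.p.

\begin{lem}[Recovery on one interval]\label{lem:recover}
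Let $I=[s,e]$ be dyadic, $x=x^I$, and $1\le K\le\poly(n)$. Fix guides $Q_{[s,t-1]}$ for $s<t\le e$, each available when $u_t$ is read. Let $R_1,\dots,R_U$ be independent and uniform in $[0,1]$. There is a procedure using $\tO(dK/\eta^2)$ bits that outputs a set $T$ and a value for each $i\in T$, with the following properties.
\begin{enumerate}
\item The last guide determines numbers $\omega_i$ with $\omega_i^2\ge\ell_i(H_I)$ whenever $x_i>0$. (If $s=e$, then $\omega_i=1$.) W.h.p., $|T|=\tO(dK)$ and $T$ contains every $i$ with $R_i\le K\omega_i^2x_i^2$.
\item The procedure can be coupled with an $\eta$-jitter $\tilde x$ of $x$, independent of $R$, so that w.h.p.\ the value output for every $i\in T$ is $\tilde x_i$.
\end{enumerate}
\end{lem}

\paragraph{Maintaining the guides.}
Lemma~\ref{lem:recover} needs guides only for earlier times. We can therefore use it inductively to build the guides themselves, together with merge-and-reduce on reverse online leverage scores \cite{BDM}.

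\begin{lem}\label{lem:guide}
There is a data structure using $\tO(d)$ bits that, w.h.p., provides at every time $t$ a guide for every window $[\tau,t]$.
\end{lem}

\subsection{Nearly Linear Space}

Set
\[
\alpha=\eta/L,\qquad K_1=4CL^4/\alpha^2,\qquad K_2=4(4L^2/\eta)^2K_1,\qquad q=\lceil9L^2/\eta\rceil .
\]
In a list of nonnegative numbers, call an entry \emph{significant} if it is positive and at least $\eta/(2L)$ times the largest entry. The \emph{trimmed sum} of the list is the sum of its significant entries.

\begin{procedure}[Sketching a window]\label{proc:main}
Maintain guides by Lemma~\ref{lem:guide}. Draw $R_1,\dots,R_U$ once, independently of the guides. On every dyadic interval run Lemma~\ref{lem:recover} with these thresholds, with $K=4K_2$, and with otherwise fresh randomness.

\emph{Update at time $t$.}
\begin{enumerate}
\item For each dyadic $I$ ending at $t$, and each coordinate $i$ recovered with value $v$, store the record $(I,i,v)$.
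\item Delete every record with $R_i>K_2v^2\ell_i(Q_{[\min I,t]})$.
\item Among records with the same level, coordinate and value, keep only the $q$ newest.
\end{enumerate}

\emph{Query $W$.} Call a record $(I,i,v)$ \emph{visible} if $I$ is a part of $W$ and $R_i\le\frac14K_2v^2\ell_i(Q_W)$. Let $x_i''$ be the trimmed sum of the values of the stored visible records for $i$. Select $i$ if $R_i\le p_i'':=\min(1,K_1(x''_i)^2\ell_i(Q_W))$. Run Procedure~\ref{proc:factory} on the selected pairs $(x_i''a_i,p_i'')$ with $\Gamma_0=n\lambda\Id$.
\end{procedure}

Condition on valid guides. Lemma~\ref{lem:recover} couples this algorithm with jitters $\tilde x^I$ of all the vectors $x^I$. The runs are independent given $R$, and the conditional law of each jitter does not depend on $R$. So the jitters are independent of one another and of $R$. Their joint law depends only on the stream.

Let $\mathcal E$ be the event that all high-probability conclusions of Lemma~\ref{lem:recover} hold and that $\tilde x_i^I\in(1\pm\eta)x_i^I$ for all $I,i$. Then $\mathcal E$ holds w.h.p. Fix $W$. Let $x_i'$ be the trimmed sum of $\tilde x_i^I$ over \emph{all} parts $I$ of $W$, and put
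\[
p_i=\min\big(1,K_1(x_i')^2\ell_i(Q_W)\big).
\]
Trimming removes at most an $\eta$ fraction of the sum. So $x_i'\in(1\pm2\eta)x_i^W$ whenever the jitters are accurate.

\begin{lem}[Correctness of the sample]\label{lem:sample}
On $\mathcal E$, the algorithm selects exactly the indices with $R_i\le p_i$, and for these indices $x_i''=x_i'$.
\end{lem}

\begin{lem}[Space]\label{lem:space}
W.h.p., Procedure~\ref{proc:main} uses $\tO(d/\eta^6)$ bits at all times.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:sim}]
Fix valid guides and accurate jitters. This does not change the law of $R$, so $\{i:R_i\le p_i\}$ is an independent sample with probabilities $p_i$. Let $b_i=x_i'a_i$ and $\Gamma=\Sigma(x')+n\lambda\Id$. Since $x'\ge x^W/2$, inequality \eqref{eq:H} gives $Q_W\preceq4L\Gamma$. By the choice of $K_1$, the probabilities $p_i$ satisfy the hypothesis of Lemma~\ref{lem:factory}.

Recall that $AA^\top=\Id$ and $n\lambda=n^{-4}$. So Procedure~\ref{proc:factory}, applied to this sample, produces a vector within negligible distance of $Ay$, where
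\[
y_i=\xi_ix_i'+\alpha n^{-2}g_i'
\]
and the $g_i'$ are independent standard Gaussians. By Lemma~\ref{lem:sample}, the algorithm uses exactly this sample, except on an event of negligible probability.

The law of $y$ does not depend on $A$. W.h.p.\ all the Gaussians have absolute value at most $L$, and then $\big||y_i|-x_i^W\big|\le4\eta x_i^W+n^{-2}$. Replace $\eta$ by $\eta/4$. The space bound is Lemma~\ref{lem:space}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Draw $A$ and its decoder from Lemma~\ref{lem:lift}, with $\cP'(z)=\cP(|z|/n^{10})$. Run the algorithm of Theorem~\ref{thm:sim} and decode its output. Up to negligible error, this is the same as decoding $Ay$ for a vector $y$ independent of $A$ and the decoder. W.h.p.\ $\|y\|_2\le3n$, so Lemma~\ref{lem:lift} applies. The additive errors $1/(2n)$ and $1/(4n)$ sum to less than $1/n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:norm}]
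Apply Theorem~\ref{thm:main} with $\eta=\eps/10$ and with $n^4$ in place of $n$. An absolute norm is monotone in the absolute values of the coordinates. Hence $\|x^W\|\ge1$, and an $(\eta,n^{-4})$ perturbation changes the norm by at most $\eta\|x^W\|+n^{-2}\le2\eta\|x^W\|$. Take the median of $O(\log n)$ independent copies, rescale it, and take a union bound over the at most $n^2$ windows.
\end{proof}

\section{Lower bounds}

In the Augmented Index problem, Alice holds $N$ bits. Bob holds an index and all later bits, and must output the indexed bit after one message from Alice. Success probability $2/3$ requires $\Omega(N)$ bits of communication, even with shared randomness \cite{MNSW}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $q\in(h^3,2h^3]$ be prime. The universe consists of two copies of $\mathbb F_q^{2h}$, called \emph{data} and \emph{queries}. We are promised that the support contains exactly one query $u$. The task is to decide whether $\langle u,a\rangle=0$ for all data vectors $a$ in the support.

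For the sketch, choose independent uniform $r_a\in\mathbb F_q$ and store, modulo $q$,
\[
\sum_{\text{queries }u}z_u,\qquad\sum_{\text{queries }u}z_uu,\qquad w=\sum_{\text{data }a}z_ar_aa .
\]
Every positive frequency is nonzero modulo $q$, so the first two sums determine $u$. In a yes-instance $\langle u,w\rangle=0$. In a no-instance it is uniform in $\mathbb F_q$.

For the lower bound, let Alice hold $X\in\{0,1\}^{h\times h}$, ordered by rows. She runs the window algorithm on the data vectors $a_k=(e_k,X_k)$ for $k=1,\dots,h$, where $X_k$ is the $k$th row, and sends its state. To learn $X_{jl}$, Bob appends $j$ copies of the query
\[
u=\Big(-\sum_{k>j}X_{kl}e_k,\;e_l\Big).
\]
The last $h+1$ items are now $a_j,\dots,a_h$ and the copies of $u$. We have $\langle u,a_k\rangle=0$ for $k>j$ and $\langle u,a_j\rangle=X_{jl}$. So the answer reveals $X_{jl}$, and the state has $\Omega(h^2)$ bits.
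\end{proof}

Known results rule out two other strengthenings. First, the linear sketch in Theorem~\ref{thm:general} cannot be replaced by an insertion-only algorithm or a mergeable summary. The largest item in the support has such a summary of $O(\log U)$ bits, but needs linear space on windows \cite{DGIM}. Second, there is no converse reduction with polylogarithmic overhead. A constant-factor matching on $V$ vertices can be found on windows in $\tO(V)$ bits \cite{CMS}, while linear sketches need $V^{2-o(1)}$ bits \cite{AKLY}.

\section{Appendix}

\subsection{Histogram Lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:buckets}]
Fix the stored sums and a bucket $B$. Let $\pi$ be a uniform ordered pair of distinct colors, let $v_\pi$ be the corresponding difference of $B$, and put $N'=v_\pi+N_B$. Measure entropy in nats. By Pinsker's inequality,
\[
\mathrm H(N')-\mathrm H(N_B)=\mathrm I(\pi;N')\ge\frac13\sum_{c\ne c'}\TV\big(v_{(c,c')}+N_B,\;N'\big)^2 .
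\]
Suppose that $B$ is not hidden, say because of the difference $V_1-V_2$. This difference equals $v_{(1,3)}-v_{(2,3)}$. So two of the distances on the right sum to more than $\beta$, and the right side exceeds $\beta^2/6$.

The left sides are nonnegative, and their sum over all buckets telescopes to at most $S\ln2$. Hence at most $5S/\beta^2$ buckets are not hidden. In a run of consecutive hidden buckets, each is more than twice as large as the next. So each run has at most $L$ buckets.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hist}]
The \emph{history} at a given step consists of all buckets formed so far and their multisets $\{V_1,V_2,V_3\}$. Permuting the three colors on the indices of one current bucket preserves the distribution of the coloring. It also preserves the history. Indeed, every earlier bucket is contained in this one or disjoint from it, and all decisions depend only on sizes and multisets.

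It follows that, given the history, the triples of the current buckets are independent uniform orderings of their multisets. Future colors are independent of them. So for any current bucket $B$, the sum $\sum_{j>\max B}g_jb_j$ is conditionally distributed as $N_B$ plus an independent element, and is conditionally independent of the colors in $B$.

Start with $Y_0=\mu b_a+\sum_{j=a}^kg_jb_j$, and drop terms as the procedure runs.
\begin{itemize}
\item When the singleton $\{a\}$ is first merged, drop $(\mu+g_a)b_a$.
\item Whenever the bucket containing $a$ is merged with a newer bucket $B'$, drop $\sum_{j\in B'}g_jb_j$.
\end{itemize}
If one merge triggers both, perform them in this order. Let $Y_r$ be the result of the first $r$ drops, or of all drops if there are fewer. The final value is the answer to the query. A drop of the second kind multiplies the size of the bucket of $a$ by at least $3/2$, so there are at most $2L$ such drops.

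To compare $Y_{r-1}$ and $Y_r$, condition on the history just before the merge that causes drop $r$. If there is no such merge, the two are equal. For $r=1$, the bucket $\{a\}$ is hidden and $b_a$ is one of its differences. Also $Y_1$ is distributed as $N_{\{a\}}$ plus an independent element, and $Y_0-Y_1$ is an independent multiple of $b_a$ with coefficient at most $M+1$ in absolute value. So the conditional distance is at most $(M+1)\beta$.

For $r>1$, the element $Y_r$ is distributed as $N_{B'}$ plus an independent element, and $Y_{r-1}-Y_r$ is an independent difference of the hidden bucket $B'$. So the conditional distance is at most $\beta$. Average over histories and sum over $r$.
\end{proof}

\subsection{Sampling Lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:oned}]
Let $\varphi_v$ be the density of $\cN(0,v)$, and let $f$ be the density of $h\xi+\cN(0,1)$. With $v=1+\alpha^2h^2$,
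\[
\frac{f(y)}{\varphi_1(y)}=v^{-1/2}\exp\Big(\frac{y^2}2\Big(1-\frac1v\Big)-\frac{h^2}{2v}\Big)\cosh\frac{hy}v .
\]
Define $y_0>0$ by $\theta(1+y_0^2)^2=c_0$, for a small absolute constant $c_0$. Since $(1+\alpha^2)h^2=\theta p$, Taylor expansion gives, for $|y|\le y_0$,
\begin{align*}
f(y)/\varphi_1(y)&=1+\tfrac12\theta p(y^2-1)+O\big(\theta^2p^2(1+y^2)^2\big),\\
\varphi_{1+\theta}(y)/\varphi_1(y)&=1+\tfrac12\theta(y^2-1)+O\big(\theta^2(1+y^2)^2\big).
\end{align*}
Let $r=f-(1-p)\varphi_1-p(1-\theta/4)\varphi_{1+\theta}$. Its integral is $p\theta/4$. The first-order terms above cancel, so for $|y|\le y_0$,
\[
r(y)\ge\tfrac14p\theta\,\varphi_{1+\theta}(y)-O(c_0p\theta)\,\varphi_1(y)\ge0 .
\]
For $|y|>y_0$ we have $r\ge-(1-p)\varphi_1-p\varphi_{1+\theta}$. So the negative part $r_-$ has integral at most $2e^{-y_0^2/4}$. This is negligible because $y_0^2=\Omega(\sqrt{C_1}L)$.

Let $\rho_p$ have density proportional to the positive part of $r$. The $L_1$ distance between the mixture and $f$ is then $\|\frac{p\theta}4\rho_p-r\|_1\le2\int r_-$.
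\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:factory}]
Ignore indices with $b_i=0$. Give unsampled indices the pair $(s_i,c_i)=(0,0)$, so that the pairs are independent over all $i$. Call $(\sigma_i,\alpha^2)$ the \emph{true pair} of $i$. In hybrid $k$, indices $i\le k$ use the pairs of the procedure and the others use true pairs. The output is formed from the pairs as in the procedure. Hybrid $0$ has exactly the target law, and hybrid $U$ is the procedure. So it suffices to show that hybrids $k-1$ and $k$ are negligibly close. They are identical if $p_k=1$, so assume $p_k<1$.

\emph{The other indices supply enough variance.} When $p_i<1$, the pair of the procedure satisfies $|c_i|\le v_i$ and
\[
\E c_i=(1+\alpha^2)\frac{3-\theta}4\ge\frac{1+\alpha^2}2\ge\alpha^2,\qquad
\E|c_i|\le\frac54(1+\alpha^2)\le3\,\E c_i .
\]
Let $D$ be the matrix $\alpha^2\Gamma_0+\sum_ic_ib_ib_i^\top$ in hybrid $k-1$, and let $\bar D=\E D$. Then $\bar D\succeq\alpha^2\Gamma$. Put $\hat b_i=\bar D^{-1/2}b_i$. Whenever $p_i<1$,
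\[
v_i\|\hat b_i\|_2^2\le\frac{2\,b_i^\top\Gamma^{-1}b_i}{\theta p_i\alpha^2}\le\frac{2C_1}{CL}=:\kappa .
\]
The matrices $X_i=(c_i-\E c_i)\hat b_i\hat b_i^\top$ therefore have norm at most $2\kappa$, and
\[
\sum_i\E X_i^2\preceq3\kappa\sum_i(\E c_i)\hat b_i\hat b_i^\top\preceq3\kappa\Id .
\]
By Lemma~\ref{lem:bern}, $D\succeq\frac34\bar D$ w.h.p. Also $(\alpha^2+v_k)b_kb_k^\top\preceq2\kappa\bar D$. Hence, w.h.p.,
\[
D':=\alpha^2\Gamma_0+\sum_{i\ne k}c_ib_ib_i^\top-v_kb_kb_k^\top\succeq0 .
\]

\emph{Replacing one index.} Fix all pairs with $i\ne k$, and suppose that $D'\succeq0$. In both hybrids the output is distributed as
\[
\cN\Big(\sum_{i\ne k}s_ib_i,\;D'\Big)+Xb_k,\qquad\text{where } X=s_k+\cN(0,v_k+c_k)
\]
is independent of the first term. For the true pair, $X/\sqrt{v_k}$ is $h\xi+\cN(0,1)$ with $h=v_k^{-1/2}$. For the pair of the procedure, its law is the mixture in Lemma~\ref{lem:oned} with $p=p_k$. That lemma completes the proof.
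\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:recover}]
We use CountSketch \cite{CCF} with random scalings, as in precision sampling \cite{AKO}.

\emph{Weights.} Set $w_i(s)=1$. For $t>s$, let $w_i(t)$ be the least power of two that is at least both $1/n$ and $\min(1,\ell_i(Q_{[s,t-1]})^{1/2})$. Put $\omega_i=w_i(e)$.

If $x_i>0$, then $a_ia_i^\top\preceq H_I$, so $\ell_i(H_I)\le1$. Since $Q_{[s,e-1]}\preceq H_I$, we get $\omega_i^2\ge\ell_i(H_I)$. Since $Q_{[s,t-1]}\preceq4Q_{[s,e-1]}$, we also have $w_i(t)\ge\omega_i/2$ for all $t\in I$.

Let $x_{i,w}$ count the times $t\in I$ with $u_t=i$ and $w_i(t)=w$, and put $y_i=\sum_wwx_{i,w}$. Then $y_i\ge\omega_ix_i/2$. We claim that
\begin{equation}\label{eq:y}
\sum_iy_i^2=O(dL^3).
\end{equation}
Let $\Phi_t=\Sigma(x^{[s,t]})+\lambda\Id$. Suppose that $u_t=i$ is the $r_t$th occurrence of $i$ in $I$. Then $\Phi_t-\Phi_{t-1}=(2r_t-1)a_ia_i^\top$ and $\Phi_t\preceq4\Phi_{t-1}+a_ia_i^\top$. By the Sherman--Morrison formula, $\min(1,\ell_i(\Phi_{t-1}))\le5\ell_i(\Phi_t)$. Together with \eqref{eq:H}, this gives $w_i(t)^2=O(n^{-2}+L\,\ell_i(\Phi_t))$ for $t>s$. Now $\sum_t(2r_t-1)\le n^2$, so Lemma~\ref{lem:pot} yields
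\[
\sum_{i,w}w^2x_{i,w}^2\le\sum_t(2r_t-1)\,w_{u_t}(t)^2=O(dL^2).
\]
There are $O(L)$ weights, so \eqref{eq:y} follows by Cauchy--Schwarz.

Let $\chi_i=\lceil R_i^{-1/2}\rceil$ and $z_i=\chi_iy_i$. W.h.p.\ all $R_i$ are at least $n^{-C}$, and $\E[\chi_i^2\mathbf 1(R_i\ge n^{-C})]=O(L)$. By \eqref{eq:y} and a Chernoff bound, w.h.p.\ $\sum_i\min(z_i^2,1)\le Z$ for a fixed $Z=O(dL^4)$. Fix such thresholds $R$.

\emph{Tables.} Put $\gamma=1/(4\sqrt K)$, $B=\lceil60Z/\gamma^2\rceil$ and $E_i=\gamma\sqrt{R_i}/\omega_i$. A table has a random hash function $\psi:[U]\to[B]$, random signs $\sigma_i$, and counters
\[
c[b,w]=\sum_{j:\psi(j)=b}\sigma_j\chi_jx_{j,w}.
\]
Its estimate of $x_i$ is $(\sigma_i/\chi_i)\sum_{w\ge\omega_i/2}c[\psi(i),w]$. The error of this estimate has the form
\begin{equation}\label{eq:err}
\sigma_i\cdot\frac{2\sqrt{R_i}}{\omega_i}\sum_{j\ne i,\;\psi(j)=\psi(i)}\sigma_jz_{ij},
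\qquad\text{with fixed } 0\le z_{ij}\le z_j .
\end{equation}
With probability at least $1-Z/B$, no $j\ne i$ with $z_j>1$ collides with $i$. By Chebyshev's inequality, the other terms of the sum add up to more than $\gamma/2$ in absolute value with probability at most $4Z/(\gamma^2B)$. So the error exceeds $E_i$ with probability at most $1/12$.

We keep $10k+1$ batches of $CL$ independent tables, where $k$ is as in the definition of jitter. This takes $\tO(dK/\eta^2)$ bits. Let $\hat x_i^0$ be the median estimate in batch $0$. W.h.p.\ $|\hat x_i^0-x_i|\le E_i$ for all $i$. Define
\[
T=\{i:\hat x_i^0\ge3E_i\}.
\]
This set contains every $i$ with $x_i\ge4E_i$, which is the condition $R_i\le K\omega_i^2x_i^2$. Every $i\in T$ has $x_i\ge2E_i$, and hence $z_i\ge\gamma$. So $|T|\le Z/\gamma^2$. This proves the first property.

\emph{Independent unbiased estimates.} Fix batch $0$. For $i\in T$, call a later table \emph{usable} if no other member of $T$ collides with $i$. With probability at least $9/10$, a table is usable and has error at most $E_i$. So w.h.p., for every $i\in T$, more than half of the tables in each batch have both properties.

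By \eqref{eq:err}, this event is determined by the hash functions and the signs outside $T$. Fix these as well. The error of each usable table for $i$ is now a fixed number times the sign $\sigma_i$ of that table. These signs are independent over tables and over $i\in T$.

Let $\hat x_i^j$ be the median over the usable tables in batch $j\ge1$, taking the midpoint if their number is even. The variables $\hat x_i^j$ are independent. Each is symmetric about $x_i$ and lies in $[x_i/2,3x_i/2]$. In particular $\E\hat x_i^j=x_i$.

\emph{Thinning.} For each $i\in T$, generate an independent Poisson process of rate $3\hat x_i^0$. Keep its $j$th arrival with probability $\hat x_i^j/(3\hat x_i^0)\le1$. Averaging over the estimates, arrivals are kept independently with probability exactly $x_i/(3\hat x_i^0)\ge2/9$. The kept arrivals thus form a Poisson process of rate $x_i$, independently for different $i$. W.h.p.\ the first $10k$ arrivals include $k$ kept ones, and we output the resulting jitter.

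To define $\tilde x$, continue with ideal coins if the estimates run out, and use fresh jitters outside $T$. If one of the earlier high-probability events fails, use fresh jitters everywhere. Given everything we fixed, including $R$, the vector $\tilde x$ always has the law of an $\eta$-jitter of $x$. This proves the second property.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:guide}]
Let $\eps=1/(100L)$. A \emph{row} consists of an index $i$, a weight $c$ and a timestamp, and represents $c\,a_ia_i^\top$. For each dyadic $J=[s,e]$, run Lemma~\ref{lem:recover} with accuracy $1/10$, with $K=3CL\eps^{-2}$, and with fresh thresholds and coins. The guides it needs are built from intervals ending before $e$, so they are independent of this randomness. By induction on time we may assume that they are valid.

Let $\tilde x^J$ be the coupled jitter, and define $\tilde H_W$ like $H_W$ but using these jitters. W.h.p.\ $0.81H_W\preceq\tilde H_W\preceq1.21H_W$. At time $e$, working upward through the levels, we build a list of rows for $J$ in two steps.
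\begin{enumerate}
\item Let $p_i$ be $\min(1,CL\eps^{-2}\omega_i^2(\tilde x_i^J)^2)$, rounded up to a power of two if positive. Every $i$ with $R_i\le p_i$ is recovered. For each such $i$, create a row with weight $(\tilde x_i^J)^2/p_i$ and timestamp $s$. Pool these rows with the lists of the children of $J$, if any.
\item Order the pooled matrices $B_1,B_2,\dots$ by decreasing timestamp, and let $\Phi_j=\lambda\Id+B_1+\dots+B_j$. Keep row $j$ independently with probability $\min(1,CL\eps^{-2}\tr(B_j\Phi_j^{-1}))$, rounded up in the same way, and divide its weight by that probability.
\end{enumerate}
For a suffix $V$ of $J$, the list estimates $\tilde H_V$ by the sum of its rows with timestamp in $V$, plus $\lambda\Id$ times the number of dyadic intervals in $V$. We claim that, for $J$ of level $h$, all these estimates have relative spectral error at most $5\eps(h+1)\le0.05$.

The jitter is independent of the thresholds. So by Lemma~\ref{lem:bern} with $H=2H_J$, the new rows in step 1 approximate $\Sigma(\tilde x^J)$ to within $2\eps H_J\preceq3\eps\tilde H_J$. They affect only the suffix $V=J$. In step 2, the rows with timestamp in $V$ form an initial segment, and the pooled estimate for $V$ dominates each $\Phi_j$ in that segment. By Lemma~\ref{lem:bern} again, the estimate changes by a factor $1\pm\eps$. The claim follows by induction and a union bound over $J$ and $V$.

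By Lemma~\ref{lem:pot} and a Chernoff bound, each list has $\tO(d)$ rows. W.h.p.\ no row of probability below $n^{-C}$ is ever kept, so each weight can be stored by its exponents in $O(L)$ bits.

At time $t$ we keep only the lists of the parts $J$ of $[1,t]$, and one unfinished recovery procedure per level. For $W=[\tau,t]$ we have $\tilde H_W=\sum_J\tilde H_{W\cap J}$. Half the sum of the corresponding estimates lies between $H_W/4$ and $H_W$, so it is a guide.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Fix $i$, and consider the possible records $(I,i,v)$ with $I$ a part of $W$ and $v=\tilde x_i^I$. We first show that such a record is stored if it is visible and significant.

Visibility gives $R_i\le K_2v^2\ell_i(H_W)$. Since $H_I\preceq H_W$ and $v\le2x_i^I$, the record is recovered. Since $Q_{[\min I,t']}\preceq H_W$ for every $t'\le t$, it is never deleted in step 2.

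Suppose that it is deleted in step 3. Then $W$ contains $q$ disjoint intervals on which the jitter of coordinate $i$ equals $v$. So $x_i^W\ge qv/(1+\eta)$, and the largest value over the parts of $W$ is at least $(1-\eta)x_i^W/(2L)\ge qv/(4L)$. This exceeds $2Lv/\eta$, contradicting significance.

Visibility is monotone in $v$. So if any record for $i$ is visible, a record of the largest value is visible and stored. The two trimmed sums then use the same cutoff. In all cases, therefore, $x_i''\le x_i'$, and an index with $R_i>p_i$ is not selected.

Now suppose that $R_i\le p_i$. Every significant value is at least $\eta x_i'/(4L^2)$, so by the choice of $K_2$ its record is visible. Hence $x_i''=x_i'$, and $i$ is selected.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:space}]
We have $K_2=\tO(\eta^{-4})$. The guides and the $L$ unfinished recovery procedures thus use $\tO(d/\eta^6)$ bits. It remains to count the records at a fixed time $t$.

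Let $N_i$ be the number of dyadic $I\subseteq[1,t]$ with $R_i\le16K_2(x_i^I)^2\ell_i(H_{[\min I,t]})$. These variables are independent. On $\mathcal E$, step 2 leaves at most $N_i$ records for coordinate $i$. Applying Lemma~\ref{lem:pot} to each level, from the newest interval to the oldest, gives
\[
\sum_i\E N_i\le16K_2\sum_I\tr\big(\Sigma(x^I)H_{[\min I,t]}^{-1}\big)=O(K_2dL^2).
\]
On $\mathcal E$ there are $O(L/\eta)$ possible values, so step 3 leaves at most $q'=O(qL^2/\eta)$ records for each coordinate. A Chernoff bound for the variables $\min(N_i,q')$ shows that w.h.p.\ there are $O(K_2dL^2+q'L)$ records. Each takes $O(L)$ bits. Take a union bound over $t$.
\end{proof}

\subsection{From Turnstile Algorithms to Real Sketches}

\begin{proof}[Proof of Lemma~\ref{lem:lift}]
Put $M_0=n^{10}$, $r=n^8$ and $N=n^{26}$. Include a step counter, capped at $n^{30}$, in the state of the algorithm. The state then has $S'=S+O(\log n)$ bits. We write $[v]$ for coordinatewise rounding to the nearest integer. To \emph{feed} an integer vector is to present its unit updates in a fixed order.

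Draw independent $g_1,\dots,g_N\sim\cN(0,5U\cdot\Id_U)$. Feed $z_k=[g_k]$ for $k=1,\dots,N$, and let $Z=\sum_kz_k$. Let $\Pi$ consist of the random string of the algorithm and its states after each of these vectors. Given $y$, draw $g\sim\cN(0,\Id_U)$ and feed $[M_0y+rg]-Z$. Let $\nu_\Pi(y)$ be the law of the final answer given $\Pi$.

Suppose $\|y\|_2\le3n$. Except with exponentially small probability, this stream has length at most $n^{30}$, and its sum $z=[M_0y+rg]$ satisfies $\|z/M_0-y\|_\infty\le1/(4n)$. The stream is independent of the random string. So, averaged over $\Pi$, a draw from $\nu_\Pi(y)$ is an answer of the required kind with probability $1-\delta-O(1/n)$.

We will define $A$ from $\Pi$. On input $b$, the decoder draws from $\nu_\Pi(A^\top b)$. The second property holds because of the Gaussian term $rg$, as $M_0/r=n^2$. For the first, it suffices to show that $\nu_\Pi(y)$ and $\nu_\Pi(A^\top Ay)$ are $O(1/n)$-close for all but a $1/n$ fraction of $\Pi$.

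\emph{Choice of $A$.} Given $\Pi$, the $g_k$ are independent. Each is a Gaussian conditioned on the set of vectors that cause one prescribed change of state. With probability at least $1-1/n$, all these sets have Gaussian measure at least $2^{-S'}/(nN)=:e^{-\Lambda}$, where $\Lambda=O(S+\log n)$. Fix such a $\Pi$; for other $\Pi$ let $A$ be any unit row. All moments below are conditional on $\Pi$. If $\Lambda>U$, take $A=\Id_U$ and we are done. So assume $\Lambda\le U$.

The conditional law of $g_k$ has relative entropy at most $\Lambda$ with respect to $\cN(0,5U\cdot\Id_U)$. Gaussians maximize entropy for a given covariance. Hence $G_k=\mathrm{Cov}(g_k)/(5U)$ satisfies
\[
\tr G_k-U-\ln\det G_k\le2\Lambda .
\]
By convexity, so does the average of the $G_k$. Each eigenvalue $\mu$ contributes $\mu-1-\ln\mu\ge0$ to the left side, and this exceeds $0.19$ when $\mu\le1/2$. So the average has at most $11\Lambda$ eigenvalues below $1/2$.

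Let $D_k=\mathrm{Cov}(z_k)$ and $D=\sum_kD_k$. For a unit vector $w$ we have $\Var\langle w,z_k\rangle\ge\frac12\Var\langle w,g_k\rangle-U/4$. It follows that $D$ has at most $11\Lambda$ eigenvalues below $N$. Let the rows of $A$ be corresponding orthonormal eigenvectors.

\emph{Invariance along the kernel.} Let $v=M_0(y-A^\top Ay)$, so that $v\in\ker A$ and $\|v\|_2\le3n^{11}$. There is $w\in\ker A$ with
\[
Dw=v,\qquad\|w\|_2\le\|v\|_2/N,\qquad w^\top Dw\le\|v\|_2^2/N .
\]
Put $\bar z_k=z_k-\E z_k$. Gaussian concentration of the norm, with a loss of a factor $e^{\Lambda}$ for the conditioning, gives $\E\|\bar z_k\|_2^3=O\big(U^{3/2}(U+\Lambda)^{3/2}\big)=O(n^3)$.

Fix a set of answers and a point $a\in\R^U$. For $\zeta\in\R^U$, let $f(\zeta)$ be the probability, over $g$, that feeding $[a-\zeta+rg]$ from the last state of $\Pi$ produces an answer in this set. Then $f$ is the convolution of a $[0,1]$-valued function with $\cN(0,r^2\Id_U)$, so its Hessian has operator norm at most $r^{-2}$. Expand $f$ around $Z-\bar z_k$, which is independent of $z_k$:
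\begin{align*}
\E\big[\langle w,\bar z_k\rangle f(Z)\big]
&=\big\langle D_kw,\;\E\nabla f(Z-\bar z_k)\big\rangle+O(\|w\|_2n^3/r^2)\\
&=\big\langle D_kw,\;\E\nabla f(Z)\big\rangle+O(\|w\|_2n^3/r^2).
\end{align*}
Sum over $k$. The left side is then at most $(w^\top Dw)^{1/2}$ in absolute value. Therefore
\[
\big|\langle v,\E\nabla f(Z)\rangle\big|\le\|v\|_2\big(N^{-1/2}+O(n^3/r^2)\big)=O(n^{-2}).
\]
This bounds the derivative of $\E f(Z)$ with respect to $a$ along $v$, at every point $a$. Integrating from $a=M_0A^\top Ay$ to $a=M_0y$ gives $\TV(\nu_\Pi(y),\nu_\Pi(A^\top Ay))=O(n^{-2})$.
\end{proof}

\end{document}
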